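\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\Sel}{\mathrm{Sel}}
\DeclareMathOperator{\Sec}{Sec}
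\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Proj}{Proj}

\title[Selmer sections in Hilbert modular varieties]{The Selmer Section Conjecture for complete intersections in Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study locally geometric Galois sections on subvarieties of twisted Hilbert modular varieties over totally real fields. Suppose that the twist is of Steinberg or supercuspidal type at one finite place $v$. We show that for every subvariety the projection of the finite descent locus to the $v$-adic points is exactly the set of rational points. For smooth projective complete intersections of dimension at least two we deduce that rational points are in bijection with Selmer sections. No hypothesis on Mordell--Weil ranks, Tate--Shafarevich groups or $p$-adic periods is needed. We also obtain, over every number field and in every dimension $n\geq2$, varieties of general type with trivial Albanese variety and arbitrarily many rational points for which this bijection holds. The proofs combine potential modularity with an isogeny theorem over $p$-adic fields.
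\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a geometrically integral variety over a number field $K$. Every rational point $a\in X(K)$ gives a section $s_a$ of the exact sequence
\begin{equation}\label{eq:fes}
1\longrightarrow\pi_1(X_\Kbar)\longrightarrow\pi_1(X)\longrightarrow G_K\longrightarrow1,
\end{equation}
well defined up to conjugation by $\pi_1(X_\Kbar)$. A section $s$ is called \emph{Selmer} if there is an adelic point $(x_w)_w\in X(\bA_K)$ such that, for each place $w$, the restriction of $s$ to a decomposition group $G_w$ is conjugate to $s_{x_w}$. We then say that $(x_w)_w$ \emph{belongs to} $s$. Write $\Sec(X/K)^{\Sel}$ for the set of conjugacy classes of Selmer sections. For a finite place $v$, write $X(K_v)^{\Sel}$ for the set of $v$-components of adelic points which belong to some Selmer section. By a theorem of Harari and Stix \cite[Theorem~11]{HS}, this is the projection to $X(K_v)$ of the finite descent locus. We have a map and an inclusion
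\begin{align}
X(K)&\longrightarrow\Sec(X/K)^{\Sel},\label{eq:kummer}\\
X(K)&\subseteq X(K_v)^{\Sel}.\label{eq:single}
\end{align}

We say that $X$ \emph{satisfies the Selmer Section Conjecture} if \eqref{eq:kummer} is bijective. For projective hyperbolic curves this is the global half of Grothendieck's Section Conjecture, see \cite[Conjecture~1.2]{BKL}. In higher dimension it fails for many varieties, and the problem is to find classes for which it holds. Equality in \eqref{eq:single} is the profinite counterpart of the single prime version of Kim's Conjecture formulated by Li and L\"udtke \cite[Conjecture~2.3]{LL}.

The usual proofs of these statements pass through an abelian or unipotent quotient of the fundamental group and require a small rank. Stoll \cite[Theorem~8.6]{Stoll} treats curves mapping non-trivially to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups; see \cite{OAI,Fermat} for recent results on modular and Fermat curves. Stix \cite[Corollary~6]{Stix} treats curves with a non-constant unit over fields with finite unit group. For $\bP^1\smallsetminus\{0,1,\infty\}$, some of these cases were reproved by the Chabauty--Kim method in \cite{BKL} and \cite[Theorem~1.4(c)]{LL}. Without a rank hypothesis, Betts and Stix \cite{BS} proved that $X(K_v)^{\Sel}$ is finite when $X$ is a projective hyperbolic curve and $K$ has no CM subfield. In this paper we prove both statements for a class of varieties of arbitrary dimension, with no condition on ranks.

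Let $E$ be a totally real field of degree $g$ with ring of integers $\cO$, and let $\fl$ be a prime of $E$ of residue characteristic $\ell>2g+1$. Let $M$ be a free $\cO/\fl^m$-module of rank~$2$, where $m\geq1$, with a continuous $G_K$-action and an equivariant isomorphism $\bigwedge^2M\cong(\cO/\fl^m)(1)$. The \emph{twisted Hilbert modular variety} $\cH_M$ over $K$ classifies polarised abelian $g$-folds with real multiplication by $\cO$ and a level structure of type $M$; see \S\ref{sec:hmv}. We call $M$ \emph{discrete} at a finite place $v\nmid\ell$ if one of the following holds:
\begin{itemize}
\item the image of the inertia group $I_v$ in $\GL(M/\fl M)$ has order divisible by $\ell$;
\item $M/\fl M$ is an absolutely irreducible representation of $G_v$.
\end{itemize}
For example, if $A$ is an abelian variety as above which does not have potentially good reduction at $v$, then $A[\fl]$ is discrete at $v$ for almost all $\fl$. Subvarieties are always locally closed and geometrically integral.

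\begin{thm}[The Selmer Section Conjecture]\label{main:section}
Let $K$ be totally real, let $g\geq2$, and assume that $M$ is discrete at some place. Let $X\subseteq\cH_M$ be a subvariety such that $\pi_1(X_\Kbar)\to\pi_1(\cH_{M,\Kbar})$ is injective. Then
\[
X(K)\longrightarrow\Sec(X/K)^{\Sel}
\]
is a bijection. This applies to $\cH_M$ itself, and to every smooth projective complete intersection in $\cH_M$ of dimension at least $2$ (Definition~\ref{def:ci}).
\end{thm}

All these complete intersections have the same exact sequence \eqref{eq:fes} as $\cH_M$. The local conditions nevertheless single out exactly those rational points of $\cH_M$ which lie on $X$. This is a consequence of the following result, in which nothing is assumed about the fundamental group.

\begin{thm}[The locus at a single place]\label{main:single}
Let $K$ be totally real and assume that $M$ is discrete at $v$. For every subvariety $X\subseteq\cH_M$ we have
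\[
X(K_v)^{\Sel}=X(K).
\]
In particular, finite descent is the only obstruction to the existence of rational points on $X$.
\end{thm}

For $g\geq2$ the variety $\cH_M$ contains smooth projective curves through any finite set of rational points. For such curves Theorem~\ref{main:single} identifies the finite set of Betts and Stix with $X(K)$; see also Corollary~\ref{cor:curves}.

Over fields which are not totally real we still obtain examples, by passing to a sufficiently deep level.

\begin{thm}[Arbitrary number fields]\label{main:examples}
Let $K$ be any number field, and let $n\geq2$ and $N\geq1$. There is a smooth projective variety $X$ of dimension $n$ over $K$ such that
\begin{enumerate}[label=(\alph*)]
\item $X$ satisfies the Selmer Section Conjecture;
\item $X$ has at least $N$ rational points;
\item the canonical bundle of $X$ is ample, and every connected finite \'etale cover of $X_\Kbar$ has trivial Albanese variety.
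\end{enumerate}
\end{thm}

By (c), no \'etale cover of $X$ has a non-constant map to an abelian variety or to a curve of positive genus, and all these covers have trivial unipotent fundamental group. So neither Stoll's criterion nor the unipotent Chabauty--Kim method applies to them.

We do not prove Kim's Conjecture, nor the full Section Conjecture for curves. For a curve as in Theorem~\ref{main:single}, we identify a Selmer section with the section of a rational point only on $G_v$ and modulo the kernel of the monodromy representation; see Remark~\ref{rem:curves}.

\subsection{Modularity and local rigidity}

A Selmer section of $X\subseteq\cH_M$ gives a compatible system of two-dimensional Galois representations. The idea of attaching an abelian variety to this system by modularity is due to Helm and Voloch \cite{HV}, for twisted modular curves over $\bQ$. It was extended to Hilbert modular varieties by Baldi and Grossi \cite{BG}, conditionally when $K\neq\bQ$. Patrikis, Voloch and Zarhin \cite{PVZ} studied general moduli of abelian varieties, assuming the Fontaine--Mazur, Tate and Hodge conjectures. Alp\"oge \cite{Alpoge} used potential modularity to bound the heights of rational points on curves in Hilbert modular varieties.

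The modularity argument produces a rational point of the ambient moduli space. It gives no reason for this point to lie on $X$, because the Tate module of an abelian variety over a $p$-adic field usually does not determine it up to isogeny. Our main observation is that it does so at a place of discrete type (Theorem~\ref{thm:local}). As a result, the fibre at the local point $x_v$ itself descends to $K$. For Tate curves this isogeny theorem is due to Serre \cite[IV, A.1.4]{SerreBook}, and the use of toric reduction in the presence of real multiplication goes back to Ribet \cite{Ribet}. In the supercuspidal case we use Serre--Tate theory with descent data, as Volkov \cite{Volkov} did for elliptic curves over $\bQ_p$.

The place $v$ has a second use: it supplies the local hypothesis under which a potentially modular representation is known to come from an abelian variety. For this reason we need no assumption on the parity of $[K:\bQ]$. Finally, we pass from Galois representations back to sections by Serre's solution of the congruence subgroup problem.

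\subsection{Organisation of the paper}

In Section~\ref{sec:setup} we define $\cH_M$ and the Galois representation of a Selmer section. Section~\ref{sec:local} contains the local isogeny theorem, and Section~\ref{sec:modularity} the construction of a global abelian variety. In Section~\ref{sec:points} we combine them to prove Theorem~\ref{main:single} and the first assertion of Theorem~\ref{main:section}. Complete intersections and Theorem~\ref{main:examples} are treated in Section~\ref{sec:ci}.

\section{Selmer sections on twisted Hilbert modular varieties}\label{sec:setup}

In this section $K$ is any number field. For each place $w$ we fix an embedding $\Kbar\subseteq\Kbar_w$, so that $G_w\subseteq G_K$. The letter $r$ denotes a rational prime and $\lambda$ a prime of $E$. We put $E_r=E\otimes\bQ_r$ and $\hO=\cO\otimes\widehat\bZ$, and we write $\fd$ for the different of $E$.

\subsection{Real multiplication}

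An \emph{abelian $E$-variety} over a field of characteristic zero is an abelian variety $A$ of dimension $g$ with an embedding $E\to\End^0(A)=\End(A)\otimes\bQ$. Its rational Tate module $V_rA=\bigoplus_{\lambda\mid r}V_\lambda A$ is free of rank~$2$ over $E_r$. If $\cO$ acts on $A$, then $T(A)=\prod_rT_rA$ is free of rank~$2$ over $\hO$.

We use the following standard fact \cite[Chapter~II]{Ribet}. If a number field $F$ acts up to isogeny on an abelian variety with good reduction at $w$, then the characteristic polynomial of $\Frob_w$ on the $\mu$-adic Tate module has coefficients in $\cO_F$ and does not depend on the prime $\mu$ of $F$, as long as $\mu$ and $w$ have different residue characteristics.

\subsection{The moduli space}\label{sec:hmv}

Suppose that $\cO$ acts on $A$ and that $\theta\colon A\to A^\vee$ is an $\cO$-linear polarisation. Its Weil pairing has the form $\Tr_{E/\bQ}\circ\,\psi$ for a unique alternating $\hO$-bilinear form $\psi$ on $T(A)$ with values in $\fd^{-1}\hO(1)$. The kernel of $\theta$ equals $A[\fd]$ if and only if $\psi$ is an isomorphism $\bigwedge^2_{\hO}T(A)\cong\hO(1)$.

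\begin{defn}
Let $M$ be as in the introduction. We denote by $\cH_M$ the moduli space over $K$ of triples $(A,\theta,\alpha)$, where $A$ is an abelian scheme of relative dimension $g$ with an action of $\cO$, $\theta$ is an $\cO$-linear polarisation with kernel $A[\fd]$, and $\alpha\colon T(A)/\fl^m\cong M$ is an $\cO$-linear isomorphism of \'etale sheaves respecting the pairings.
\end{defn}

Let $\Gamma$ be the kernel of $\SL_2(\cO)\to\SL_2(\cO/\fl^m)$. It embeds in a pro-$\ell$ group, and $\GL_{2g}(\bZ)$ has no element of order $\ell>2g+1$. Hence $\Gamma$ is torsion-free and the triples have no non-trivial automorphisms. So $\cH_M$ is a fine moduli space. It is a twist of a component of the usual Hilbert modular variety \cite{Rapoport}, is smooth, quasi-projective and geometrically connected, and has complex points $\Gamma\backslash\mathfrak H^g$, where $\mathfrak H$ is the upper half plane.

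Let $\cA\to\cH_M$ be the universal abelian scheme. For a subvariety $X\subseteq\cH_M$ with geometric point $\bar x$ we have the monodromy representation
\[
\rho\colon\pi_1(X,\bar x)\longrightarrow\GL_{\hO}\bigl(T(\cA_{\bar x})\bigr).
\]
Both $\psi$ and $\alpha$ are equivariant for $\rho$, where $\pi_1(X,\bar x)$ acts on $\hO(1)$ and on $M$ through $G_K$.

\begin{thm}[Serre {\cite[\S2]{SerreCSP}}]\label{thm:csp}
Let $g\geq2$. Every subgroup of finite index in $\SL_2(\cO)$ is a congruence subgroup and has finite abelianisation.
\end{thm}

The restriction of $\rho$ to $\pi_1(\cH_{M,\Kbar})=\widehat\Gamma$ is induced by the inclusion $\Gamma\subseteq\SL_2(\hO)$. This gives:

\begin{cor}\label{cor:faithful}
If $g\geq2$, then $\rho$ is injective on $\pi_1(\cH_{M,\Kbar})$.\qed
\end{cor}

\subsection{The Tate module of a Selmer section}\label{sec:tate}

Let $X\subseteq\cH_M$ be a subvariety, let $s$ be a Selmer section of $X$, and let $(x_w)_w$ be an adelic point belonging to $s$. Put $A_w=\cA_{x_w}$. Fix a finite place $v$ and take as base point the geometric point $\bar x\in X(\Kbar_v)$ given by $x_v$. Then $s_{x_v}\colon G_v\to\pi_1(X,\bar x)$ is a well-defined homomorphism. We choose $s$ in its conjugacy class so that
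\begin{equation}\label{eq:normalise}
s|_{G_v}=s_{x_v}.
\end{equation}
Let $T$ be the module $T(A_v)$ with $G_K$ acting through $\rho\circ s$. We write $T_\lambda$ for its $\lambda$-component, and $V_\lambda$ and $V_r$ for the associated rational representations.

\begin{lemma}\label{lem:system}
The representation $T$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The action of $G_K$ extends the natural action of $G_v$ on $T(A_v)$.
\item The maps $\psi$ and $\alpha$ are $G_K$-equivariant. In particular, $\det V_\lambda$ is the cyclotomic character.
\item For each finite place $w$ we have $T\cong T(A_w)$ as $\hO[G_w]$-modules, and $A_w$ has good reduction for almost all $w$.
\item If $A_w$ has good reduction, there is $P_w\in\cO[t]$ such that, for all $\lambda$ of residue characteristic different from that of $w$, the representation $V_\lambda$ is unramified at $w$ and $\Frob_w$ has characteristic polynomial $P_w$. The roots of $P_w$ have absolute value $(\mathrm Nw)^{1/2}$ under every complex embedding.
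\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is \eqref{eq:normalise}, and (b) holds because $s$ is a section. The isomorphism in (c) comes from the conjugacy of $s|_{G_w}$ and $s_{x_w}$. The abelian scheme $\cA|_X$ extends to a model of $X$ over a ring of $S$-integers, and almost all $x_w$ are integral on this model. This proves (c), and (d) follows from (c).
\end{proof}

\section{A local isogeny theorem}\label{sec:local}

Let $k$ be a finite extension of $\bQ_p$.

\begin{defn}
An abelian $E$-variety $A$ over $k$ is of \emph{Steinberg type} if it does not have potentially good reduction. It is of \emph{supercuspidal type} if it has potentially good reduction and $V_\lambda A$ is an absolutely irreducible representation of $G_k$ for some $\lambda\nmid p$. It is of \emph{discrete type} if it is of one of these two types.
\end{defn}

\begin{lemma}\label{lem:discrete}
If $M$ is discrete at $v$, then $\cA_x$ is of discrete type for every $x\in\cH_M(K_v)$.
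\end{lemma}

\begin{proof}
We may assume that $A=\cA_x$ has potentially good reduction. Then $I_v$ acts on $V_\ell A$ through a finite group whose elements have characteristic polynomials in $\bZ[t]$, of degree $2g$ \cite[Theorem~2]{ST}. As $\ell-1>2g$, this group has order prime to $\ell$. Therefore $M/\fl M$ must be absolutely irreducible under $G_v$, and then so is $V_\fl A$.
\end{proof}

\begin{thm}\label{thm:local}
Let $A$ be an abelian $E$-variety of discrete type over $k$.
\begin{enumerate}[label=(\alph*)]
\item For every prime $r$, including $r=p$, we have $\End_{E_r[G_k]}(V_rA)=E_r$.
\item Let $B$ be an abelian $E$-variety over $k$ such that $V_rA\cong V_rB$ as $E_r[G_k]$-modules for all $r$. Then there is an $E$-linear isogeny $A\to B$ over $k$.
\end{enumerate}
\end{thm}

In (b), the variety $B$ has the same type as $A$, by the criterion of N\'eron--Ogg--Shafarevich. We treat the two types separately.

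\subsection{The Steinberg case}

Choose a finite Galois extension $k'/k$ over which $A$ has split semistable reduction. The rational character group of the toric part is a non-zero $E$-vector space, so the toric part has dimension $g$. Thus $A_{k'}$ is the rigid analytic quotient of a split torus by a lattice $\Lambda$ \cite{BL}. If $L$ is the cocharacter group of the torus, the lattice is given by a map $q\colon\Lambda\to L\otimes k'^\times$ such that $\ord\circ\,q\colon\Lambda\to L$ is injective with finite cokernel. For every $r$ there is an exact sequence of $E_r[G_{k'}]$-modules
\begin{equation}\label{eq:toric}
0\longrightarrow L\otimes\bQ_r(1)\longrightarrow V_rA\longrightarrow\Lambda\otimes\bQ_r\longrightarrow0,
\end{equation}
whose class is the Kummer class of $q$.

The $E$-vector spaces $\Lambda\otimes\bQ$ and $L\otimes\bQ$ are one-dimensional, and $q$ is $E$-linear. After choosing bases, $q$ becomes an element $q_A\in k'^\times\otimes_\bZ E$ with $\ord(q_A)\in E^\times$. The class of \eqref{eq:toric} is the image of $q_A$ under the Kummer map
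\[
\delta_r\colon k'^\times\otimes_\bZ E\longrightarrow H^1(k',\bQ_r(1))\otimes_\bQ E.
\]
The valuation extends to an $E_r$-linear map $\ord$ from the target of $\delta_r$ to $E_r$. Moreover, $\delta_p$ is injective, because the map from $k'^\times$ to its pro-$p$ completion has finite kernel.

\begin{proof}[Proof of Theorem~\ref{thm:local} for Steinberg type]
Since $\ord(q_A)$ is a unit of $E_r$, each $\lambda$-component of \eqref{eq:toric} is a non-split extension of two distinct characters. Its endomorphisms are therefore scalars. This proves (a), even with $G_{k'}$ in place of $G_k$.

For (b), enlarge $k'$ so that $B$ also has split toric reduction. Let $\phi\colon V_pA\to V_pB$ be an isomorphism of $E_p[G_k]$-modules. It respects the sequences \eqref{eq:toric}, so $\delta_p(q_B)=u\,\delta_p(q_A)$ for some $u\in E_p^\times$. Applying $\ord$ gives
\[
u=\ord(q_B)/\ord(q_A)\in E^\times.
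\]
Hence $q_B=uq_A$, by the injectivity of $\delta_p$. A suitable positive integer multiple of $u$ is then an isogeny between the two tori which carries the first lattice into the second. It induces an $E$-linear isogeny $f\colon A_{k'}\to B_{k'}$. By (a) over $k'$, the map $V_p(f)$ is an $E_p$-multiple of $\phi$. So it commutes with $G_k$, and $f$ is defined over $k$.
\end{proof}

\subsection{The supercuspidal case}

\begin{proof}[Proof of Theorem~\ref{thm:local} for supercuspidal type]
Let $B$ be as in (b); to prove (a) we take $B=A$. Choose a finite Galois extension $k'/k$ over which $A$ and $B$ have good reduction, and put $G=\Gal(k'/k)$. Let $A'$ and $B'$ be the resulting abelian schemes over $\cO_{k'}$, with special fibres $\bar A$ and $\bar B$. The group $G$ acts semilinearly on $A'$ and $B'$, hence on $\bar A$ and $\bar B$. It therefore acts $E$-linearly on the space
\[
H=\Hom^0_E(\bar A,\bar B)
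\]
of $E$-linear homomorphisms up to isogeny over the residue field of $k'$. Tate's theorem over finite fields \cite{Tate66,WM} gives $G$-equivariant isomorphisms
\begin{align}
H\otimes\bQ_r&\cong\Hom_{E_r[G_{k'}]}(V_rA,V_rB)\qquad(r\neq p),\label{eq:tate-r}\\
H\otimes\bQ_p&\cong\Hom^0_{E_p}(\bar A[p^\infty],\bar B[p^\infty]).\label{eq:tate-p}
\end{align}
Take $G$-invariants in \eqref{eq:tate-r} and pass to a component $\lambda$ at which $V_\lambda A$ is absolutely irreducible. We find $\dim_EH^G=1$. With $B=A$, this proves (a) for all $r\neq p$.

By \cite[Theorem~4]{Tate67}, the Tate module functor is fully faithful on $p$-divisible groups over $\cO_{k'}$. Reduction of homomorphisms of $p$-divisible groups is injective. Using \eqref{eq:tate-p} and taking $G$-invariants, we obtain an $E_p$-linear injection
\begin{equation}\label{eq:reduction}
\Hom_{E_p[G_k]}(V_pA,V_pB)=\Hom^0_{E_p}(A'[p^\infty],B'[p^\infty])^G\hookrightarrow H^G\otimes\bQ_p.
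\end{equation}
The target is free of rank one over $E_p$. The source contains an isomorphism, hence a free submodule of rank one. Comparing dimensions over $\bQ_p$, we see that \eqref{eq:reduction} is bijective. This proves (a) for $r=p$.

Let $0\neq\bar f\in H^G$. As \eqref{eq:reduction} is surjective, after multiplying $\bar f$ by a positive integer we may assume that it is a homomorphism $\bar A\to\bar B$ and that $\bar f[p^\infty]$ lifts to a homomorphism $A'[p^\infty]\to B'[p^\infty]$. By the Serre--Tate theorem \cite[Theorem~1.2.1]{Katz}, $\bar f$ lifts compatibly modulo all powers of the maximal ideal of $\cO_{k'}$. By Grothendieck's existence theorem it lifts to $f\colon A'\to B'$. The map $V_p(f)$ generates the source of \eqref{eq:reduction} over $E_p$, so it is an isomorphism of $E_p[G_k]$-modules. Thus $f$ is an $E$-linear isogeny defined over $k$.
\end{proof}

\subsection{Residual representations}

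\begin{lemma}\label{lem:residual-local}
Let $A$ be an abelian $E$-variety over $k$ on which $\cO$ acts. The following hold for almost all $\lambda$.
\begin{enumerate}[label=(\alph*)]
\item If $A$ is of Steinberg type, some element of $G_k$ acts on $T(A)/\lambda$ as a non-trivial unipotent element.
\item If $A$ is of supercuspidal type, then $T(A)/\lambda$ is absolutely irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
We keep the notation of the two proofs above and let $\lambda\mid r$ with $r\neq p$.

(a) An element $\sigma$ of the inertia group of $k'$ acts on $T_rA$ as $1+t_r(\sigma)\cdot(\ord\circ\,q)$, where $t_r$ is the tame character. It is enough that $r$ does not divide the order of the cokernel of $\ord\circ\,q$.

(b) Take $B=A$. The Frobenius endomorphism of $\bar A$ lies in $H^G=E$, so $G_{k'}$ acts on $T_\lambda A$ by scalars. Thus $G_k$ acts on $\End_{\cO_\lambda}(T_\lambda A)$ through $G$. Suppose that $r\nmid\#G$. Averaging projectors over $G$ shows that $T(A)/\lambda$ is semisimple. Taking $G$-invariants commutes with reduction modulo $\lambda$, so by Theorem~\ref{thm:local}(a) the endomorphisms of $T(A)/\lambda$ are scalars. Hence it is absolutely irreducible.
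\end{proof}

\section{Abelian varieties attached to Selmer sections}\label{sec:modularity}

In this section $K$ is totally real. We use the following consequence of potential modularity. The method is Taylor's \cite{Taylor}, and the statement in this generality is Snowden's.

\begin{thm}[{\cite[Theorem~1.1.1 and Corollary~1.1.2(4)]{Snowden}}]\label{thm:snowden}
Let $r\geq7$ and let $W$ be a continuous two-dimensional representation of $G_K$ over $\overline\bQ_r$. Assume that
\begin{enumerate}[label=(\roman*)]
\item $W$ is unramified at almost all places and has cyclotomic determinant;
\item $W$ is de Rham at all places above $r$, with Hodge--Tate weights in $\{0,-1\}$, where the cyclotomic character has weight $-1$;
\item the residual representation is irreducible on $G_{K(\zeta_r)}$;
\item $W|_{G_v}$ is indecomposable for some finite place $v\nmid r$.
\end{enumerate}
Then there are an abelian variety $B'$ over $K$, a number field $F\subseteq\End^0(B')$ of degree $\dim B'$, and an embedding $\iota\colon F\to\overline\bQ_r$ such that $W\cong V_rB'\otimes_{F\otimes\bQ_r,\,\iota}\overline\bQ_r$.
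\end{thm}

Note that (i) implies that $W$ is totally odd. We keep the notation of \S\ref{sec:tate} and assume for the rest of this section that $A_v$ is of discrete type. Let $p$ be the residue characteristic of $v$.

\begin{lemma}\label{lem:residual-global}
There are infinitely many primes $\lambda\mid r$ such that $T/\lambda$ is an absolutely irreducible representation of $G_{K(\zeta_r)}$.
\end{lemma}

\begin{proof}
Suppose first that $A_v$ is of supercuspidal type. Take $r\equiv1\bmod 8p$ large. By Lemma~\ref{lem:residual-local}, $T/\lambda$ is absolutely irreducible on $G_v$. If it became reducible on $G_{K(\zeta_r)}$ over $\overline\bF_r$, it would be a sum of two characters there. These are distinct, as otherwise the projective image of $G_K$ would be cyclic. The stabiliser of the two eigenlines then has index~$2$ in $G_K$ and contains $G_{K(\zeta_r)}$, so it equals $G_{K(\sqrt r)}$. But $r$ is a square in $\bQ_p$, so this group contains $G_v$, a contradiction.

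Suppose now that $A_v$ is of Steinberg type. We adapt an argument of Serre \cite{Serre72}. Take $r$ large and completely split in $K$ and $E$. By Lemma~\ref{lem:residual-local}, the image of $G_K$ in $\GL(T/\lambda)=\GL_2(\bF_r)$ has order divisible by $r$. It therefore contains $\SL_2(\bF_r)$ or lies in a Borel subgroup \cite[Proposition~15]{Serre72}. In the first case $G_{K(\zeta_r)}$ has image $\SL_2(\bF_r)$, and we are done. We show that the second case occurs for only finitely many $r$.

Let $\chi_1,\chi_2\colon G_K\to\bF_r^\times$ be the diagonal characters. Their product is the mod-$r$ cyclotomic character $\omega$. By Lemma~\ref{lem:system}(c) and the semistable reduction theorem, there is an even integer $e>0$, independent of $r$, such that both $\chi_i^e$ are unramified outside $r$. For $w\mid r$, the $\chi_i$ come from finite flat group schemes of order $r$ over $\cO_{K_w}=\bZ_r$. So one of them is trivial on $I_w$ and the other equals $\omega$ on $I_w$.

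Fix a prime $\mathfrak R\mid r$ of the Galois closure $\widetilde K$ of $K$. It identifies the places $w\mid r$ with the embeddings $\tau\colon K\to\widetilde K$. Let $\Sigma$ be the set of $\tau$ at which $\chi_1$ is ramified. Class field theory, applied to $\chi_1^e$, gives
\[
\prod_{\tau\in\Sigma}\tau(u)^e\equiv1\bmod\mathfrak R\qquad\text{for all }u\in\cO_K^\times.
\]
Since $K$ is totally real, Dirichlet's unit theorem provides, for each non-empty proper set $\Sigma$ of embeddings, a unit for which this product is different from $1$. So for large $r$ the set $\Sigma$ is empty or consists of all embeddings. One of the $\chi_i^e$ is then unramified at all places, and $\chi_i^{eh}=1$, where $h$ is the class number of $K$.

Fix a place $w$ of good reduction. By Lemma~\ref{lem:system}(d), the number $\det(1-\Frob_w^{eh}\mid V_\lambda)$ is a non-zero element of $\cO$ which does not depend on $\lambda$. We have just shown that it is divisible by $\lambda$. This bounds $r$.
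\end{proof}

\begin{prop}\label{prop:motive}
There is an abelian $E$-variety $B$ over $K$ such that $V_rB\cong V_r$ as $E_r[G_K]$-modules for all $r$.
\end{prop}

\begin{proof}
Choose $\lambda\mid r_0$ as in Lemma~\ref{lem:residual-global}, with $r_0\geq7$ and $r_0\neq p$, and put $W=V_\lambda\otimes_{E_\lambda}\overline\bQ_{r_0}$. Conditions (i) and (ii) of Theorem~\ref{thm:snowden} follow from Lemma~\ref{lem:system}, and (iv) follows from Theorem~\ref{thm:local}(a). We obtain $B'$, $F$ and $\iota$. Replacing $F$ by a finite extension and $B'$ by the corresponding power, we may assume that $F$ contains $E$ and that $\iota$ extends the embedding $E\subseteq E_\lambda\subseteq\overline\bQ_{r_0}$. Put $d=[F:E]$. For almost all $w$, the characteristic polynomial over $F$ of $\Frob_w$ on $B'$ equals $P_w$, since this is true after applying $\iota$.

For an embedding $\sigma\colon F\to\overline\bQ_r$ put $W_\sigma=V_rB'\otimes_{F\otimes\bQ_r,\,\sigma}\overline\bQ_r$. By Faltings' theorems \cite{Faltings}, $W_\sigma$ is semisimple and its endomorphism algebra is $\End^0_F(B')\otimes_{F,\sigma}\overline\bQ_r$. The dimension of this algebra does not depend on $\sigma$, and it equals $1$ for $\sigma=\iota$. So every $W_\sigma$ is irreducible. By the Chebotarev and Brauer--Nesbitt theorems, $W_\sigma\cong V_r\otimes_{E_r,\sigma}\overline\bQ_r$. It follows that all $V_\lambda$ are absolutely irreducible, and that
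\[
V_rB'\cong V_r^{\oplus d}\qquad\text{as $E_r[G_K]$-modules, for all $r$.}
\]

By Faltings again, $D=\End^0_E(B')$ satisfies $D\otimes\bQ_r\cong\mathrm M_d(E_r)$. Thus $D$ is a central simple $E$-algebra of degree $d$. Choose a real place of $K$. Then $D$ acts $E$-linearly on the subspace of $H_1(B'(\bC),\bQ)$ fixed by complex conjugation. This subspace has dimension $\dim B'=dg$ over $\bQ$, hence dimension $d$ over $E$. Therefore $D\cong\mathrm M_d(E)$. A primitive idempotent of $D$ cuts out an isogeny factor $B$ of $B'$ with $V_rB\cong V_r$ for all $r$.
\end{proof}

\section{Rational points from Selmer sections}\label{sec:points}

\subsection{Descending the local point}

The first two results hold over an arbitrary number field $K$.

\begin{prop}\label{prop:descent}
In the situation of \S\ref{sec:tate}, assume that $A_v$ is of discrete type and that there is an abelian $E$-variety $B$ over $K$ with $V_rB\cong V_r$ as $E_r[G_K]$-modules for all $r$. Then $x_v$ is a rational point $a\in X(K)$, and $\rho\circ s=\rho\circ s_a$. If $\rho$ is injective on $\pi_1(X_\Kbar)$, then $s=s_a$.
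\end{prop}

\begin{proof}
Fix isomorphisms $\phi_r\colon V_rB\to V_r$ of $E_r[G_K]$-modules. By Lemma~\ref{lem:system}(a) and Theorem~\ref{thm:local}(b), there is an $E$-linear isogeny $f\colon B_{K_v}\to A_v$. By Theorem~\ref{thm:local}(a), each map $V_r(f)\colon V_rB\to V_rA_v=V_r$ is an $E_r$-multiple of $\phi_r$. Consequently it commutes with the whole group $G_K$.

The kernel of $f$ is the subgroup $\bigoplus_rV_r(f)^{-1}(T_rA_v)/T_rB$ of the torsion of $B(\Kbar)$. It is therefore stable under $G_K$. The quotient $A=B/\ker f$ is an abelian variety over $K$, and $f$ induces an isomorphism
\begin{equation}\label{eq:model}
A_{K_v}\cong A_v
\end{equation}
for which $T(A)\cong T$ is $G_K$-equivariant.

Use \eqref{eq:model} to transport the $\cO$-action, the polarisation $\theta$ and the level structure $\alpha$ to $A_{K_v}$. A homomorphism over $\Kbar_v$ between abelian varieties over $K$ is defined over $\Kbar$, and it is defined over $K$ as soon as the induced map on Tate modules commutes with $G_K$. The action of $G_K$ on $T$ is $\cO$-linear, and $\psi$ and $\alpha$ are equivariant by Lemma~\ref{lem:system}(b). So all three structures are defined over $K$.

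The triple $(A,\theta,\alpha)$ is thus a point $a\in\cH_M(K)$ whose image in $\cH_M(K_v)$ is $x_v$. As $x_v$ lies on $X$, so does $a$. The geometric point $\bar x$ lies over $a$, so $s_a$ is a well-defined homomorphism to $\pi_1(X,\bar x)$. Since triples have no automorphisms, \eqref{eq:model} is the canonical identification of $(\cA_a)_{K_v}$ with $\cA_{x_v}$. The equivariance of $T(A)\cong T$ now says that $\rho\circ s_a=\rho\circ s$. For the last assertion, note that $s(\sigma)s_a(\sigma)^{-1}$ lies in $\pi_1(X_\Kbar)\cap\ker\rho$ for every $\sigma\in G_K$.
\end{proof}

\begin{prop}\label{prop:injective}
Assume that $M$ is discrete at $v$. Two points $x,y\in\cH_M(K_v)$ with conjugate sections are equal. In particular, \eqref{eq:kummer} is injective for every subvariety $X\subseteq\cH_M$.
\end{prop}

\begin{proof}
The conjugacy gives an isomorphism $\phi\colon T(\cA_x)\to T(\cA_y)$ of $\hO[G_v]$-modules which respects $\psi$ and $\alpha$. By Theorem~\ref{thm:local} there is an $E$-linear isogeny $f\colon\cA_x\to\cA_y$, and $V_\lambda(f)=u_\lambda\phi$ with $u_\lambda\in E_\lambda^\times$. Theorem~\ref{thm:local}(a) also gives $\End_E^0(\cA_x)=E$, so $f^*\theta_y=\theta_x\circ c$ for some $c\in E^\times$. Comparing pairings, we get $u_\lambda^2=c$ for all $\lambda$. Hence $c$ is a square in $E$.

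Divide $f$ by a square root of $c$ in the isogeny category. Then $u_\lambda=\pm1$ for all $\lambda$, and we may choose the root so that $u_\fl=1$. Now $f$ maps $T(\cA_x)$ onto $T(\cA_y)$, so it is an isomorphism. It respects the polarisations and the level structures, whence $x=y$.
\end{proof}

\subsection{Totally real fields}

The following statement requires no hypothesis on $M$.

\begin{thm}\label{thm:general}
Let $K$ be totally real and let $X\subseteq\cH_M$ be a subvariety. Let $s$ be a Selmer section of $X$ and let $(x_w)_w$ be an adelic point belonging to $s$. Suppose that $\cA_{x_v}$ is of discrete type for some finite place $v$. Then $x_v$ is a rational point $a\in X(K)$. If moreover $g\geq2$ and $\pi_1(X_\Kbar)\to\pi_1(\cH_{M,\Kbar})$ is injective, then $s$ is conjugate to $s_a$.
\end{thm}

\begin{proof}
Combine Propositions~\ref{prop:motive} and~\ref{prop:descent} with Corollary~\ref{cor:faithful}.
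\end{proof}

\begin{proof}[Proof of Theorems~\ref{main:section} and~\ref{main:single}]
Let $M$ be discrete at $v$. By Lemma~\ref{lem:discrete}, Theorem~\ref{thm:general} applies to every adelic point belonging to a Selmer section. This gives $X(K_v)^{\Sel}=X(K)$. Under the hypotheses of Theorem~\ref{main:section} it also gives the surjectivity of \eqref{eq:kummer}, and injectivity is Proposition~\ref{prop:injective}. Complete intersections satisfy the hypothesis on fundamental groups by Lemma~\ref{lem:lefschetz} below.
\end{proof}

For curves, the Selmer condition can be removed by means of the $p$-adic Section Conjecture. This is the statement, proved in the recent preprint \cite{OAI}, that every section of a smooth projective curve of genus at least $2$ over a finite extension of $\bQ_p$ comes from a rational point. We use it only in the next corollary.

\begin{cor}\label{cor:curves}
Let $K$ be totally real, let $M$ be discrete at $v$, and let $C\subseteq\cH_M$ be a smooth projective curve. For every section $s$ of $\pi_1(C)\to G_K$ there is a unique $a\in C(K)$ such that $s|_{G_v}$ and $s_a|_{G_v}$ are conjugate. In particular, $\pi_1(C)\to G_K$ splits if and only if $C(K)\neq\emptyset$.
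\end{cor}

\begin{proof}
The universal cover of $C(\bC)$ has a non-constant holomorphic map to $\mathfrak H^g$, so $C$ has genus at least $2$. By \cite{OAI} and the real Section Conjecture \cite[\S16.1]{StixBook}, the section $s$ is Selmer. Now apply Theorem~\ref{main:single} and Proposition~\ref{prop:injective}.
\end{proof}

\begin{rem}\label{rem:curves}
In Corollary~\ref{cor:curves}, suitable representatives of $s$ and $s_a$ agree on $G_v$ and have the same image under $\rho$. The geometric fundamental group of a hyperbolic curve does not embed in $\SL_2(\hO)$, so this does not show that $s=s_a$. The Section Conjecture for $C$ would follow if two Selmer sections with these two properties were always conjugate. We do not know how to prove this.
\end{rem}

\section{Complete intersections over arbitrary number fields}\label{sec:ci}

\subsection{Complete intersections}

Let $K$ be any number field and let $g\geq2$. Let $\omega_\cH$ be the canonical bundle of $\cH_M$. By the Koecher principle,
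\[
\cH_M^*=\Proj\bigoplus_{i\geq0}H^0(\cH_M,\omega_\cH^{\otimes i})
\]
is a model over $K$ of the Baily--Borel compactification \cite{BB}. It is a normal projective variety, and the complement of $\cH_M$ in it is the finite set of cusps. Fix a projective embedding of $\cH_M^*$ over $K$.

\begin{defn}\label{def:ci}
A \emph{smooth projective complete intersection} in $\cH_M$ is the last term $X_c$, with $1\leq c<g$, of a chain $\cH_M^*=X_0\supset X_1\supset\dots\supset X_c$ in which $X_1$ contains no cusp and each $X_i$ with $i\geq1$ is a smooth hypersurface section of $X_{i-1}$ over $K$.
\end{defn}

By Bertini's theorem, applied to hypersurfaces of large degree, there are such varieties of every dimension from $1$ to $g-1$ through any finite subset of $\cH_M(K)$.

\begin{lemma}\label{lem:lefschetz}
Let $X\subseteq\cH_M$ be a smooth projective complete intersection of dimension at least $2$. Then $X$ is geometrically connected, its canonical bundle is ample, and $\pi_1(X(\bC))\to\Gamma$ is an isomorphism. In particular $\pi_1(X_\Kbar)\cong\pi_1(\cH_{M,\Kbar})$, and every connected finite \'etale cover of $X_\Kbar$ has trivial Albanese variety.
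\end{lemma}

\begin{proof}
We have $g\geq3$. After a Veronese embedding, $X_1$ is cut out by a hyperplane. The Lefschetz theorem for smooth quasi-projective varieties \cite[Part~II, \S1.2]{GM} says that the intersection of $\cH_M(\bC)$ with a small neighbourhood of this hyperplane has the same $\pi_i$ as $\cH_M(\bC)$ for $i<g-1$. The hyperplane avoids the cusps and meets $\cH_M$ transversally, so this intersection retracts onto $X_1(\bC)$. The classical Lefschetz theorem applies to the remaining steps. Ampleness follows from the adjunction formula, because $\omega_\cH|_{X_1}$ is ample. The last assertion follows from Theorem~\ref{thm:csp}.
\end{proof}

\subsection{Construction of examples}

\begin{proof}[Proof of Theorem~\ref{main:examples}]
Choose $g>n$ with $2^g\geq N$, and a totally real field $E$ of degree $g$ in which $2$ splits completely. Let $C$ be the elliptic curve
\[
y^2+xy+y=x^3+x^2
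\]
over $K$. It has $j$-invariant $-1/15$, and $(0,0)$ is a point of order $4$. Put $A=\cO\otimes_\bZ C$. The trace form of $\cO$ gives a polarisation of $A$ for which $\psi$ is the $\cO$-linear extension of the Weil pairing of $C$. Since $C$ has no complex multiplication, every $V_\lambda A$ is an absolutely irreducible representation of $G_K$, and $\End^0_E(A)=E$.

Fix a place $v\mid3$ of $K$. Choose a prime $\fl$ of $E$ of degree one, whose residue characteristic $\ell>2g+1$ does not divide $\ord_v(3)$. Put $M_m=T(A)/\fl^m$. By the theory of the Tate curve, the image of $I_v$ on $M_1=C[\ell]$ has order divisible by $\ell$. So all $M_m$ are discrete at $v$.

\emph{Rational points.} The point of order $4$ defines a $G_K$-stable lattice $L\supset T_2C$ with $L/T_2C\cong\bZ/4$. The lattice $2L$ is different from $T_2C$, and the Weil pairing is perfect on it. For each prime $\fq\mid2$ of $E$ we have $T_\fq A=T_2C$. Given a set $I$ of such primes, replace $T_\fq A$ by $2L$ for all $\fq\in I$. The resulting lattice is stable under $\cO$ and $G_K$, and $\psi$ is perfect on it. It defines an abelian variety $A_I$ isogenous to $A$, with a polarisation with kernel $A_I[\fd]$ and with $T_\fl A_I=T_\fl A$. We obtain compatible points $a_I\in\cH_{M_m}(K)$ for all $m$. An isomorphism between $a_I$ and $a_J$ is an element of $\End^0_E(A)=E$ which preserves $\psi$. It is therefore $\pm1$, which forces $I=J$. So these are $2^g$ distinct points.

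\emph{The variety.} Let $Y\subseteq\cH_{M_1}$ be a smooth projective complete intersection of dimension $n$ through all $a_I$, and let $Y_m\subseteq\cH_{M_m}$ be its preimage. By Lemma~\ref{lem:lefschetz}, $Y_m$ is a geometrically connected finite \'etale cover of $Y$ and satisfies (b) and (c). By Corollary~\ref{cor:faithful}, $\rho$ is injective on its geometric fundamental group. We show that $X=Y_m$ satisfies (a) for large $m$.

Since $Y$ is projective, there is a finite set $S$ of places, containing those above $\ell$, such that $\cA_y$ has good reduction for all finite $w\notin S$ and all $y\in Y(K_w)$. By Faltings' lemma \cite[proof of Satz~5]{Faltings}, there is a finite set $\Sigma$ of finite places outside $S$ with the following property: two continuous representations $G_K\to\GL_2(\cO_\fl)$ unramified outside $S$ have the same character as soon as they have the same Frobenius traces at $\Sigma$. For $w\in\Sigma$, only finitely many elements of $\cO$ have all conjugates bounded by $2(\mathrm Nw)^{1/2}$. Choose $m$ so large that these elements are pairwise incongruent modulo $\fl^m$, for each $w\in\Sigma$.

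\emph{The sections.} Let $s$ be a Selmer section of $Y_m$, with Tate module $T$. Then $T/\fl^m\cong T(A)/\fl^m$ as $G_K$-modules. By Lemma~\ref{lem:system}(d) and the choice of $m$, the representations $T_\fl$ and $T_\fl A$ have the same traces at $\Sigma$. Hence they have the same character. So the polynomials $P_w$ of $T$ are those of $A$ for all $w\notin S$. Since every $V_\lambda A$ is absolutely irreducible, it follows that $V_r\cong V_rA$ for all $r$. By Lemma~\ref{lem:discrete} and Proposition~\ref{prop:descent}, $s$ comes from a point of $Y_m(K)$. This point is unique by Proposition~\ref{prop:injective}.
\end{proof}

\end{document}
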